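# A soul theorem for collapsing with a lower sectional curvature bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that if $n$-manifolds with a uniform lower sectional curvature bound converge to an Alexandrov space $X$, then their small metric balls are disk bundles over closed manifolds of dimension at most $n-\dim X$. This confirms, in a stronger form, a conjecture of Kapovitch. We also show that a compact manifold with convex boundary and almost nonnegative curvature is diffeomorphic to a disk bundle over a closed submanifold.

## 1 Introduction

Let $M_m^n$ be complete Riemannian manifolds with $\sec\ge k$ converging to an Alexandrov space $X$. Their local topology is described by Perelman's stability theorem [Per91] when $\dim X=n$, and by Yamaguchi's fibration theorem [Yam91] when $X$ is smooth. For an arbitrary limit, Kapovitch proved the following.

**Theorem 1.1** ([Kap05, Theorem 1.1, Remarks 6.5 and 6.7]). *For every $x_0\in X$ there is $r_0>0$ such that, if $x_m\to x_0$ and $0<r\le r_0$, then for large $m$ the ball $\bar B(x_m,r)$ is simply homotopy equivalent to a finite complex of dimension at most $n-\dim X$.*

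He conjectured that the complex can be taken to be a closed manifold [Kap05, Remark 6.6]. For orientable manifolds of dimensions three and four, small balls were studied by Shioya and Yamaguchi [SY00] and by Yamaguchi [Yam12], using rescaling and soul theorems for Alexandrov spaces. The four-dimensional description allows unions of two disk bundles as well as disk bundles.

We prove the conjecture, and show that the ball is a single disk bundle in every dimension.

**Theorem 1.2.** *Let $M_m^n$ be complete Riemannian manifolds with $\sec\ge k$, and let $(M_m,x_m)\to(X,x_0)$ in the pointed Gromov–Hausdorff topology. There is $r_0=r_0(X,x_0)>0$ with the following property. For every $r\in(0,r_0]$ and all large $m$, there is a closed connected smooth submanifold $S_m\subset B(x_m,r)$ such that*

1. *$\bar B(x_m,r)$ is homeomorphic to the normal disk bundle of $S_m$;*
2. *$B(x_m,r)$ is diffeomorphic to the normal bundle of $S_m$;*
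3. *$\dim S_m\le n-\dim X$.*

Theorem 1.1 is used only to deduce (3) from (1).

**Example 1.3.** Every dimension allowed by (3) occurs when $d=\dim X\ge1$. For $j\le n-d$, take $M_m=\frac1mT^j\times\mathbb R^{d-1}\times\frac1mP$. Here $P$ is a paraboloid of dimension $n-d-j+1$, or a line if this dimension is one.

Theorem 1.2 has a form which does not mention a limit space.

**Corollary 1.4.** *There is $c=c(n)>0$ with the following property. If $M^n$ is complete with $\sec\ge-1$, $p\in M$ and $0<R\le1$, then for some $r\in[cR,R]$ the ball $\bar B(p,r)$ is homeomorphic to a disk bundle, possibly of rank zero, over a closed manifold.*

Yamaguchi [Yam12] decomposed an orientable 4-manifold collapsing to an interval into at most four disk bundles. Two always suffice.

**Corollary 1.5.** *If closed manifolds $M_m^n$ with $\sec\ge k$ converge to a nondegenerate closed interval, then for large $m$ they are diffeomorphic to unions of two disk bundles glued along their boundaries.*

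The proof also shows that the soul theorem for manifolds with boundary tolerates a small amount of negative curvature. No volume bound or upper curvature bound is needed.

**Theorem 1.6.** *There is $\epsilon(n)>0$ such that every compact connected $n$-manifold with nonempty convex boundary and $\sec\cdot\operatorname{diam}^2\ge-\epsilon(n)$ is diffeomorphic to the normal disk bundle of a closed submanifold.*

Here is an outline of the argument. We run the construction of Cheeger and Gromoll [CG72] inside $M_m$ itself. Convex sets are replaced by *almost convex* sets $C$, for which minimal geodesics between points of $C$ start almost tangentially to $C$. This is a uniform Riemannian version of subsmoothness [ADT05]. It controls all scales at once, including those at which $M_m$ looks Euclidean. At these scales we define the dimension, called the rank, and the boundary of $C$ (Section 3).

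Next we show that the distance $u$ to the boundary is almost concave (Sections 4 and 5). The difficulty is that errors could accumulate over an unbounded number of scales. We exclude this by packing arguments modeled on Gromov's critical point lemma [Gro81].

The maximum set of an almost concave function need not be connected, so it cannot serve as the next convex set. The set where $u$ has small slope, similar to the $\mu$-medial axis of [CCL09], need not be almost convex. Instead we remove from $C$ every point that can be reached from a point of large slope by sufficiently steep descents. What remains is almost convex, has lower rank, and keeps the regular neighborhood of $C$ (Section 6). After at most $n$ steps the boundary is empty, and smoothing gives the soul.

## 2 Notations and conventions

All objects depend on $m$, which we usually suppress, and all statements are for large $m$. *Fixed* means independent of $m$. By $o(1)$ we denote a quantity tending to zero as $m\to\infty$, uniformly in the points and vectors involved. The symbol $o(t)$ **always means $o(1)\cdot t$**. We write $\approx$ for $o(1)$-closeness of vectors, sets of unit vectors, or subspaces.

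To prove an estimate with error $o(1)$, it suffices to choose the points arbitrarily for each $m$ and verify it along a subsequence. We do this without comment. The phrases "for small $t$" and "sufficiently near" refer to thresholds that may depend on $m$ and on points already chosen.

We write $|xy|$ for distance and $d_A$ for the distance to a set $A$. The initial direction of an arbitrary minimal geodesic from $x$ to $y$ is $\uparrow_x^y$. The set $\Sigma_xA$ consists of the limits of $\uparrow_x^y$ as $y\to x$ in $A$. Comparison angles $\tilde\angle$ are Euclidean. We use the basic theory of Alexandrov spaces from [BGP92].

In Sections 3–6, $M$ is a complete connected $n$-manifold and $C\subset M$ is a nonempty compact set with $\operatorname{diam}C\to0$. We assume that $C$ lies in a closed convex domain, possibly all of $M$, on which $\sec\ge-1$. For $x,y,z\in C$, Toponogov's theorem and the law of cosines give

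$$\angle(\uparrow_x^y,\uparrow_x^z)\ge\tilde\angle yxz-o(1),\tag{2.1}$$

$$\cos\tilde\angle yxz=\frac{|xy|-|zy|}{|xz|}+O\Big(\frac{|xz|}{|xy|}\Big).\tag{2.2}$$

Choose $\ell=\ell_m>0$ so small that, in normal coordinates on each $B(x,100\ell)$ with $x\in C$, the metric rescaled by $1/\ell$ is $o(1)$-close to Euclidean in $C^2$. Expressions such as $x+tv$ and $y-x$ refer to these coordinates.

For a Lipschitz function $f$, let $\partial f(p)$ be the convex hull of the limits of gradients of $f$ at points tending to $p$. Put $f^\circ(p;v)=\max_{\xi\in\partial f(p)}\langle\xi,v\rangle$. We use the following standard facts [Cla83].

- The function $f^\circ$ is sublinear in $v$, is upper semicontinuous in $(p,v)$, and bounds upper directional derivatives from above.
- At a local minimum of $f+g$ we have $0\in\partial f+\partial g$.
- For closed $A$ and $p\notin A$, we have $d_A^\circ(p;v)=-\min\langle v,\uparrow_p^a\rangle$, where the minimum is over shortest geodesics from $p$ to $A$.

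We say that $v$ *decreases* $f$ if $f^\circ(p;v)<0$. This condition is open and convex, so it is preserved by partitions of unity.

## 3 Almost convex sets

For $x\in C$, let $V_x=V_x(C)$ be the set of all directions $\uparrow_x^y$ with $y\in C\setminus\{x\}$.

**Definition 3.1.** The set $C$ is *almost convex* if, for every $x\in C$, the set $V_x$ lies in an $o(1)$-neighborhood of $\Sigma_xC$. It has *rank at most $s$* if every $V_x$ lies in an $o(1)$-neighborhood of an $s$-dimensional subspace $L_x\subset T_xM$.

**Definition 3.2.** A compact smooth domain $N$ with $C\subset\operatorname{int}N$ is a *regular neighborhood* of $C$ if there is a smooth vector field $Y$ on $N\setminus C$ such that:

- $Y$ points strictly inward along $\partial N$;
- no forward trajectory stays in a compact subset of $N\setminus C$;
- $Y$ decreases $d_C$ sufficiently near $C$.

The results of the introduction follow from the next statement, which is proved at the end of Section 6.

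**Theorem 3.3.** *If $C$ is almost convex and $N$ is a regular neighborhood of $C$, then for large $m$ the manifold $N$ is diffeomorphic to the normal disk bundle of a closed smooth submanifold lying within $o(1)$ of $C$.*

From now on $C$ is almost convex of rank at most $s$.

**Lemma 3.4.** *Let $x\in C$.*

(a) *If $c$ is a nearest point of $C$ to $p\notin C$, then $\langle\uparrow_c^p,v\rangle\le o(1)$ for all $v\in V_c$.*

(b) *If $c\in C$ is sufficiently near $x$, then $V_x$ lies within $o(1)$ of $V_c$.*

(c) *Let $w$ be a nonnegative combination of vectors in $V_x$ whose coefficient sum is bounded by a fixed constant. Then $d_C(x+tw)=o(t)$ for small $t$. In particular, if $|w|=1$, then $w$ is within $o(1)$ of $V_x$.*

(d) *For $y\in C$ and $0<t\le|xy|$ there is $c\in C$ with $|xc|=t$ and $|cy|\le|xy|-t+o(t)$.*

*Proof.* In (a), the inner product is nonpositive on $\Sigma_cC$.

For (b), approximate $\Sigma_xC$ by finitely many directions $\uparrow_x^y$ with $y\in C\cap B(x,\ell)$. These depend continuously on the base point.

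By (a) and (b), for small $t$ the derivative of $d_C(x+tw)$ is at most $o(1)$ wherever this function is positive. This proves (c).

For (d), let $\epsilon\to0$ sufficiently slowly. Among the points $c\in C$ with $|xc|\le t$ and $|cy|\le|xy|-(1-\epsilon)|xc|$, take one nearest to $y$. If $|xc|<t$, a short step within $C$ in a direction close to $\uparrow_c^y$ gives a better point. □

Let $C^\circ$ be the set of $x\in C$ for which $V_x$ is $\frac1{10}$-dense in the unit sphere of $L_x$. By (c), it is then $o(1)$-dense. By (b), every $c\in C$ sufficiently near such an $x$ satisfies $L_c\approx L_x$ and lies in $C^\circ$. Part (c) also gives the following *interior criterion*: $x\in C^\circ$ whenever combinations as in (c) are $o(1)$-dense in a ball of fixed radius about the origin of an $s$-dimensional subspace.

We call the compact set $\Gamma=C\setminus C^\circ$ the *boundary* of $C$. It includes any lower-dimensional parts of $C$. Put $u=d_\Gamma$, with $u=\infty$ if $\Gamma=\emptyset$. A *foot* of $x$ is a nearest point of $\Gamma$.

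**Lemma 3.5.** *Let $y\in C$.*

(a) *If $w\in L_y$ and $|w|\le\min\{u(y),2\ell\}$, then $d_C(y+w)=o(|w|)$.*

(b) *If $z\in\Gamma$, $|zy|\le2\ell$, $w\in L_z$ and $|w|\le u(y)$, then $d_C(y+w)=o(|zy|)$.*

*Proof.* We may assume $y\in C^\circ$. Let $e_i$ be an orthonormal basis of $L_y$, and let $t\le2\ell$. Observe that if there are $c_i\in C$ within $t/(10n)$ of $y+te_i$, then $L_c\approx L_y$ for all $c\in C$ in the chart with $|cy|\le At$, where $A$ is fixed. Indeed, the vectors $c_i-y=(c_i-c)-(y-c)$ are within $o(t)$ of both subspaces.

Let $\epsilon=o(1)$ bound the error in this observation for $A=4$, and also the error in $L_c\approx L_y$ for $c$ sufficiently near $y$. Let $P(t)$ be the assertion that $L_c$ is $\epsilon$-close to $L_y$ for all $c\in C\cap\bar B(y,2t)$. It holds for small $t$.

Assume $P(t)$, and let $e\in L_y$ be a unit vector. If $\tau\le t$ and a nearest point $c\in C$ to $y+\tau e$ lies in $C^\circ$, then Lemma 3.4(a) shows that $y+\tau e-c$ is almost orthogonal to $L_c$, hence to $e$. Integrating the derivative of $d_C$ gives

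$$d_C(y+\tau e)\le\epsilon'\tau\qquad\text{for }\tau\le\min\{t,u(y)/(1+\epsilon')\},$$

where $\epsilon'=o(1)$ does not depend on $t$. The second restriction on $\tau$ keeps the nearest points in $C^\circ$. If $t\le u(y)/(1+\epsilon')$, the observation now gives $P(2t)$ with the same $\epsilon$. Repeated doubling proves (a).

Part (b) is trivial if $u(y)=o(|zy|)$. Otherwise (a) and the observation, with $t=u(y)$, give $L_z\approx L_y$, and (b) follows from (a). □

A unit vector $\nu$ at $z\in\Gamma$ is an *inner normal* if it is within $o(1)$ of $V_z$ and $\langle\nu,e\rangle\le0$ for all $e\in\Sigma_z\Gamma$. For example, $\uparrow_z^x$ is an inner normal if $z$ is a foot of $x\in C^\circ$.

**Lemma 3.6.** *Let $\nu$ be an inner normal at $z$, and let $H$ be the hemisphere of unit vectors $v\in L_z$ with $\langle v,\nu\rangle\ge0$. Then*

(a) *$V_z\approx H$;*

(b) *$u(y)\le\langle\nu,y-z\rangle+o(|zy|)$ for $y\in C$ with $|zy|\le2\ell$;*

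(c) *$\Sigma_z\Gamma$ is $o(1)$-dense in the equator of $H$.*

*Proof.* For small $t$ there is $c\in C$ within $o(t)$ of $z+t\nu$, and $u(c)\ge t-o(t)$. By Lemma 3.5(b), $V_z$ is $o(1)$-dense in $H$. A vector of $V_z$ at a fixed positive distance from $H$ would give $z\in C^\circ$ by the interior criterion. This proves (a).

By Lemma 3.5(b), the point $y-u(y)\nu$ is within $o(|zy|)$ of $C$, so (b) follows from (a).

Finally, let $e$ lie on the equator. For small $t$ there is $c\in C$ within $o(t)$ of $z+te$, and (b) gives $u(c)=o(t)$. This proves (c). □

## 4 Concavity of the distance to the boundary

Until the proof of Theorem 3.3 we assume $\Gamma\ne\emptyset$, so $s\ge1$. As in the Alexandrov setting [Pet07, Theorem 3.3.1], concavity of $u$ will follow from an inequality at a foot. We prove that inequality by minimizing sums of two distance functions on $\Gamma$.

**Lemma 4.1.** *Let $\nu$ be an inner normal at $z$, let $y\in C^\circ$, and fix $\lambda\in(0,1)$. Let $z'$ minimize $d_y+\lambda d_z$ on $\Gamma$. For any choice of $\uparrow_{z'}^y$ there is an inner normal $\nu'$ at $z'$, equal to $\nu$ if $z'=z$, with*

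$$\angle(\nu',\uparrow_{z'}^y)\le\arcsin\lambda+o(1).$$

*If $z'\ne z$, then for every $q\in C\setminus\{z'\}$,*

$$\cos\tilde\angle yz'q+\lambda\cos\tilde\angle zz'q\ge-o(1).\tag{4.1}$$

*Proof.* If $z'=z$, the first variation formula gives $\langle\uparrow_z^y,e\rangle\le\lambda$ for $e\in\Sigma_z\Gamma$. Now use Lemma 3.6(a),(c).

If $z'\ne z$, the first variation formula and Lemma 3.4(c) show that the direction of $\uparrow_{z'}^y+\lambda\uparrow_{z'}^z$ is an inner normal. It satisfies the angle bound. Inequality (4.1) follows from Lemma 3.6(a) and (2.1). □

**Lemma 4.2.** *Let $\nu$ be an inner normal at $z$. If $y\in C^\circ$ and $u(y)\ge(1-o(1))|zy|$, then $\uparrow_z^y\approx\nu$.*

*Proof.* Suppose the angle between these vectors is at least a fixed $\beta\in(0,\pi/2)$. Fix a large integer $J$. For $1\le j\le J$, put $\lambda_j=2^{-j}\sin\beta$ and let $z_j$ minimize $d_y+\lambda_jd_z$ on $\Gamma$. By Lemma 4.1, $r_j=|zz_j|>0$.

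Put $g_j=|zy|-|z_jy|$. Then

$$\lambda_jr_j\le g_j\le|zy|-u(y),$$

so $r_j=o(|zy|)$. Using (4.1) with $q=z$, together with (2.2), we obtain

$$g_j=(\lambda_j+o(1))r_j.$$

For $i<j$, minimality of $z_j$ gives

$$o(r_j)=g_j-\lambda_jr_j\ge g_i-\lambda_jr_i\ge(\lambda_i-\lambda_j)r_i.$$

Hence $r_i=o(r_j)$, and (2.2) gives $\cos\tilde\angle yz_iz_j=\lambda_j+o(1)$. Applying (4.1) at $z_i$ with $q=z_j$, we get

$$\cos\tilde\angle zz_iz_j\ge-\lambda_j/\lambda_i-o(1)\ge-\tfrac12-o(1).$$

The comparison angle at $z_j$ is $o(1)$, so $\tilde\angle z_izz_j\ge\pi/3-o(1)$. By (2.1), the $J$ unit vectors $\uparrow_z^{z_j}$ make pairwise angles at least $\pi/3-o(1)$. This is impossible if $J$ is large in terms of $n$. □

**Proposition 4.3.** *Fix $A>0$. Let $z$ be a foot of $x\in C^\circ$, and let $y\in C$ satisfy $0<|zy|\le\max\{Au(x),2\ell\}$. Then*

$$u(y)\le|zy|\big(\cos\tilde\angle xzy+o(1)\big).$$

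*Proof.* If $y\in\Gamma$ or $|zy|\le2\ell$, use Lemma 3.6 and (2.1). Otherwise rescale so that $|zy|=1$. Then $u(x)\ge1/A$. Since $u(y)\le1$, we may assume $\tilde\angle xzy\to\beta\in(0,\pi/2]$.

The functions $\lambda\mapsto\min_\Gamma(d_y+\lambda d_z)$ on $[0,1]$ are concave, $2$-Lipschitz and at most $1$. We may assume that they converge to a function $\mu$, so that $u(y)\to\mu(0)$. Fix $\lambda\in(0,\sin\beta)$ at which $\mu$ is differentiable, and let $z'$ be a minimizer for this $\lambda$. The number $r=|zz'|$ is a supergradient in $\lambda$ of the minimum, so $r\to\mu'(\lambda)$.

We claim that $\mu'(\lambda)>0$. If $r\to0$, then $\tilde\angle xz'y\to\beta$ and $|z'x|\le(1+o(1))u(x)$. By Lemma 4.2, the normal $\nu'$ of Lemma 4.1 satisfies $\nu'\approx\uparrow_{z'}^x$. Then (2.1) gives $\beta\le\arcsin\lambda$, a contradiction.

Put $b=|z'y|$. Inequality (4.1) with $q=z$ says that $\cos\tilde\angle yz'z\ge-\lambda-o(1)$. Therefore

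$$1\le b^2+r^2+2\lambda br+o(1)=(b+\lambda r)^2+(1-\lambda^2)r^2+o(1).$$

In the limit, $1\le\mu^2+(1-\lambda^2)(\mu')^2$. By the claim, $\mu$ is strictly increasing on $(0,\sin\beta)$, so $\mu<1$ there. Thus $(\arcsin\mu)'\ge(1-\lambda^2)^{-1/2}$ almost everywhere on this interval. Integration gives $\arcsin\mu(0)\le\pi/2-\beta$, that is, $\mu(0)\le\cos\beta$. □

## 5 The slope of the distance function

Extend $-u|_C$ to a $3$-Lipschitz function on $M$ by

$$F(p)=\min_{c\in C}\big(3|pc|-u(c)\big).$$

If $c$ realizes the minimum and $y\in C$, then $3|pc|\le3|py|+|cy|$. Hence

$$|pc|\le2|py|,\qquad|cy|\le3|py|.\tag{5.1}$$

Define the *slope* at $x\in C$ by $\sigma(x)=\min\{|\xi|:\xi\in\partial F(x)\}$. It is lower semicontinuous, and $F^\circ(x;v)\ge-\sigma(x)|v|$.

**Proposition 5.1.** *Let $x\ne y$ be points of $C$, let $v=\uparrow_x^y$, and put $Q=(u(x)-u(y))/|xy|$.*

(a) *$F^\circ(x;v)\le\max\{Q,0\}+o(1)$.*

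(b) *If $|xy|\le\ell$, or if $|xy|\le Au(x)$ for a fixed $A$, then $F^\circ(x;v)\le Q+o(1)$.*

(c) *For any $p\in M$ with $0<|py|<\ell/3$,*
$$F^\circ(p;\uparrow_p^y)\le\frac{F(y)-F(p)}{|py|}+o(1).$$

*Proof.* We first prove (a) and (b) with $F^\circ(x;v)$ replaced by the lower directional derivative $F'$ at $x$ in the direction $v$. By Lemma 3.4(c),

$$F(x+tv)\le-u(x+tv)+o(t)\qquad\text{for small }t.$$

*Suppose $x\in C^\circ$.* The first variation formula and (2.1) give $F'\le\cos\tilde\angle zxy+o(1)$ for some foot $z$ of $x$. If $|xy|=o(u(x))$, then (2.2) and $u(y)\le|zy|$ give $F'\le Q+o(1)$. Otherwise $|zy|=O(|xy|)$, and we use the identity

$$|xy|\cos\tilde\angle zxy=u(x)-|zy|\cos\tilde\angle xzy.$$

Proposition 4.3 gives (b). The remaining case of (a) is $u(x)=o(|xy|)$. There it suffices that $\cos\tilde\angle xzy\ge-o(1)$, which follows from Lemma 3.6(a).

*Suppose $x\in\Gamma$.* Then (a) holds because $u\ge0$. For (b), we may assume $|xy|\le\ell$ and $u(y)/|xy|\to a>0$. Fix $0<a'<a''<a$. For small $t$, let $c\in C$ be within $a't$ of $x+tv$.

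By Lemmas 3.5(b) and 3.4(b), $V_c$ contains, up to $o(1)$, the direction of $v+w$ for every $w\in L_x$ with $|w|\le a''$. It also contains $\uparrow_c^x$, which up to $o(1)$ is the direction of $-(v+w_0)$ for some $w_0\in L_x$ with $|w_0|\le a'$. The sums $w-w_0$ cover the ball of radius $a''-a'$ in $L_x$, so $c\in C^\circ$ by the interior criterion. Thus $u(x+tv)\ge a't$, and $F'\le-a'+o(1)$.

*Proof of (c).* Let $c$ realize $F(p)$. In normal coordinates at $y$, put $p_t=(1-t)p$ and $c_t=(1-t)c$. Then

$$F(p_t)\le F(c_t)+3(1-t+o(t))|pc|,\qquad F(p)=F(c)+3|pc|.$$

By (5.1), the estimate just proved applies to $c$ and $y$. It gives

$$\liminf_{t\downarrow0}\frac{F(p_t)-F(p)}t\le F(y)-F(c)-3|pc|+o(|py|)=F(y)-F(p)+o(|py|).$$

Apply this at points where $F$ is differentiable, and pass to limits and convex combinations of gradients. This proves (c).

Finally, for small $t$ apply (c) to $p=x$ and a point of $C$ within $o(t)$ of $x+tv$. We obtain $F^\circ(x;v)\le F'+o(1)$, which completes (a) and (b). □

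Part (b) does not cover distant points $y$ when $x$ is very near $\Gamma$. For these, the following weaker estimate is enough.

**Proposition 5.2.** *For every fixed $a>0$ there is a fixed $\tau>0$ with the following property. If $x\ne y$ in $C$ satisfy $u(y)-u(x)\ge a|xy|$, then $\sigma(x)\ge\tau$.*

*Proof.* Otherwise there are such pairs with $\sigma(x)\to0$ along a subsequence. Take all limits in $m$ along a nonprincipal ultrafilter on this subsequence.

Put $\lambda_j=2^{-j}a$. Let $r_j$ be the least distance from $x$ to a point $q\in C\setminus\{x\}$ with $u(q)-u(x)\ge\lambda_j|xq|$. For fixed $j$, Proposition 5.1(b) shows that this minimum exists, that $r_j>\ell$, and that $u(x)=o(r_j)$.

Let $(Z_j,o_j)$ be the limit of $(r_j^{-1}C,x)$, and let $u_j$ be the limit of $u/r_j$. By Lemma 3.4(d), $Z_j$ is a length space. It lies in a nonnegatively curved Alexandrov space of dimension at most $n$, so it is itself such a space. We have $u_j(o_j)=0$ and $u_j\le\lambda_j$ on the unit ball $B_j$. Equality holds at some point at distance one from $o_j$.

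**Claim 1.** *The function $u_j$ is concave.*

Let $u_j(p)>0$. By Proposition 4.3 there is $z\in Z_j$ with $|pz|=u_j(p)$ such that, for all $q\in Z_j$,

$$u_j(q)\le|zq|\cos\tilde\angle pzq=u_j(p)-|pq|\cos\tilde\angle zpq.\tag{5.2}$$

If $p$ is interior to a minimal geodesic $qq'$, then $\tilde\angle zpq+\tilde\angle zpq'\le\pi$. Thus $u_j(p)$ is at least the linear interpolation of $u_j(q)$ and $u_j(q')$. By continuity, $u_j$ cannot vanish inside a minimal geodesic if it is positive at an endpoint. The claim follows.

In particular $\{u_j>0\}$ is dense. Also $u_j\ge\lambda_jd_{o_j}$ along some geodesic from $o_j$, which gives $r_{j+1}/r_j\to0$.

**Claim 2.** *There is a noncontracting map $B_j\to B_{j+1}$.*

Represent a point $\bar q\in B_j\setminus\{o_j\}$ by points $q\in C$. Let $b$ be the limit on $Z_{j+1}$ of $(d_q-|xq|)/r_{j+1}$. By Lemma 3.4(d) there is a ray $\gamma$ from $o_{j+1}$ with $b(\gamma(t))=-t$. Send $\bar q$ to $\gamma(|o_j\bar q|)$, and send $o_j$ to $o_{j+1}$.

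Let $q',b',\gamma'$ correspond to another point $\bar q'$, and put $\alpha=\tilde\angle\bar qo_j\bar q'$. If $c\in C$ represents $\gamma(t)$, then $\tilde\angle xcq\to\pi$ and $\tilde\angle qcq'\to\alpha$. By (2.1), $\tilde\angle xcq'\le\pi-\alpha+o(1)$. So (2.2) gives $b'(\gamma(t))\ge-t\cos\alpha$, and therefore

$$|\gamma(t)\gamma'(T)|\ge T-t\cos\alpha.$$

Let $T\to\infty$. By monotonicity, all comparison angles between the two rays are at least $\alpha$. This proves the claim.

By Claim 2, the $Z_j$ eventually have the same dimension $d\ge1$, and the volumes of the $B_j$ are bounded below. A subsequence therefore converges to a $d$-dimensional space. Choose a regular point in its open unit ball, and points $p_j\in B_j$ converging to it with $u_j(p_j)>0$.

The corresponding points $z_j$ of (5.2) have the same limit, since $|p_jz_j|\le\lambda_j$. For every $\epsilon>0$ they eventually have $(d,\epsilon)$-strainers of length independent of $j$. By the splitting theorem, $(|p_jz_j|^{-1}Z_j,z_j)\to(\mathbb R^d,0)$. But (5.2) gives $\tilde\angle p_jz_jq\le\pi/2$ for every $q\ne z_j$, a contradiction. □

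## 6 Lowering the rank

For $\delta\in(0,1)$, a *$\delta$-chain* is a finite sequence $z_0,\dots,z_l$ in $C$, with $l\ge0$, such that

$$\sigma(z_0)>\delta,\qquad u(z_i)-u(z_{i+1})>\delta\,\sigma(z_i)\,|z_iz_{i+1}|.$$

Let $W_\delta$ be the set of endpoints of $\delta$-chains. It is open in $C$. The slope can drop along a chain, but not arbitrarily far.

**Lemma 6.1.** *For fixed $\delta$, we have $\liminf_m\inf_{W_\delta}\sigma>0$.*

*Proof.* Suppose there are chains, starting at points $x$, whose final slopes tend to zero. For fixed $\tau\in(0,\delta)$, let $p(\tau)$ be the first point of the chain with slope less than $\tau$. Summing the chain inequalities gives

$$a(\tau):=\frac{u(x)-u(p(\tau))}{|xp(\tau)|}\ge\delta\tau.$$

Fix a large $J$. By Proposition 5.2, we can choose fixed $\tau_1>\dots>\tau_J$ with $a(\tau_{i+1})\le\delta\tau_i/4$. Write $p_i=p(\tau_i)$, $a_i=a(\tau_i)$ and $r_i=|xp_i|$. For $i<j$ we have $a_j\le a_i/4$. Since $u$ decreases along the chain, $a_ir_i\le a_jr_j$, and hence $r_j\ge4r_i$.

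If $J$ is large in terms of $n$ and $\delta$, then by (2.1) there are $i<j$ with $\tilde\angle p_ixp_j\le\delta/8$. Put $p=p_i$ and $q=p_j$. As $|px|\le|pq|$, we have $\tilde\angle xpq\ge\pi-\delta/4$. Thus $w=\uparrow_p^x+\uparrow_p^q$ has length at most $\delta/4+o(1)$.

The part of the chain from $p$ to $q$ gives $u(p)\ge\delta\tau_j|pq|$. So Proposition 5.1(b) applies at $p$ to both $x$ and $q$, and

$$F^\circ(p;w)\le-a_i+\frac{a_jr_j}{r_j-r_i}+o(1)\le-\tfrac23\delta\tau_i+o(1).$$

This contradicts $F^\circ(p;w)\ge-\sigma(p)|w|\ge-\frac14\delta\tau_i-o(1)$. □

Let $\eta\to0$ be a positive sequence bounding the errors in Proposition 5.1(a), and in (b) for $|xy|\le\ell$. By Lemma 6.1 and a diagonal choice, we can let $\delta\to0$ so slowly that

$$\eta\le\delta\min\Big\{1,\inf_{W_\delta}\sigma\Big\}.$$

Put $W=W_\delta$ and $D=C\setminus W$. The set $D$ is compact, and $\sigma\le\delta$ on it. It is nonempty, because a maximum point of $u|_C$ minimizes $F$ and so has slope zero.

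If $z\in W$ and $y\in D$, then $y$ cannot be appended to a chain ending at $z$. Together with Proposition 5.1(a), this gives

$$u(z)-u(y)\le\delta\sigma(z)|zy|,\qquad F^\circ(z;\uparrow_z^y)\le2\delta\sigma(z).\tag{6.1}$$

**Lemma 6.2.** *The set $D$ is almost convex.*

*Proof.* Let $x,y\in D$ and $v=\uparrow_x^y$. If $x\notin\overline W$, then $\Sigma_xD=\Sigma_xC$ and there is nothing to prove. Otherwise put

$$\sigma_*=\liminf_{W\ni z\to x}\sigma(z)\in(0,3].$$

The first inequality of (6.1) gives $u(x)-u(y)\le\delta\sigma_*|xy|$, so $F^\circ(x;v)\le2\delta\sigma_*$. By upper semicontinuity,

$$F^\circ(z;v)\le3\delta\sigma(z)\qquad\text{for }z\in W\text{ sufficiently near }x.\tag{6.2}$$

Let $p=x+tv$ with $t$ small. Then $F(p)\le F(x)+7\delta t$. Since $\sigma(x)\le\delta$, Proposition 5.1(b) gives $u(c)\le u(x)+2\delta|xc|$ for $c\in C\cap B(x,\ell)$. By (5.1), $F\ge F(x)-12\delta t$ on $\bar B(p,t)$.

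Let $z$ minimize $F+\psi$ on $\bar B(p,t)$, where $\psi=\max\{d_p-8\delta t,0\}$. The preceding bounds give $|zp|\le27\delta t$, so $z$ is interior to the ball. Moreover $z\in C$. Otherwise, moving toward a point that realizes $F(z)$ would decrease $F$ at rate $3$, while $\psi$ is $1$-Lipschitz.

Suppose $z\in W$. Since $0\in\partial F(z)+\partial\psi(z)$ and $\sigma(z)>0$, we have $|zp|\ge8\delta t$, and some positive multiple $\xi$ of $\uparrow_z^p$ lies in $\partial F(z)$. As $|\xi|\ge\sigma(z)$, inequalities (6.1) and (6.2) give

$$\langle\uparrow_z^p,\uparrow_z^x\rangle\le2\delta,\qquad\langle\uparrow_z^p,v\rangle\le3\delta.$$

Now $p-z=(x-z)+tv$ and $|xz|\le2t$. Hence $|zp|\le7\delta t+O(t^2)$ as $t\to0$ with $m$ held constant, a contradiction.

Thus $z\in D$, and $d_D(x+tv)\le27\delta t$ for all small $t$. □

**Lemma 6.3.** *The set $D$ has rank at most $s-1$.*

*Proof.* Otherwise, along a subsequence, there are $x\in D$ and $v_1,\dots,v_s\in V_x(D)$, each at least a fixed positive distance from the span of the preceding ones. Put $w=\sum v_i$.

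By Lemma 3.4 applied to $D$, for small $t$ there is $c\in D$ within $o(t)$ of $x+tw$, and $V_c(D)$ contains $v_1,\dots,v_s$ and $-w/|w|$ up to $o(1)$. Hence $V_c(D)$ is $o(1)$-dense in the unit sphere of their span. It follows that $c\in C^\circ$ and $V_c(C)\approx\Sigma_cD$.

In particular, the direction from $c$ to a foot is within $o(1)$ of $\Sigma_cD$. So there is $y\in D$ with $0<|cy|<\ell$ and $u(y)\le u(c)-|cy|/2$. Proposition 5.1(b) gives $\sigma(y)\ge\frac12-o(1)$, contradicting $\sigma(y)\le\delta$. □

**Lemma 6.4.** *Every regular neighborhood $N$ of $C$ is a regular neighborhood of $D$.*

*Proof.* Let $Y$ be the field of Definition 3.2. Choose $\rho<\ell/10$ such that $\{d_C\le3\rho\}\subset\operatorname{int}N$ and $Y$ decreases $d_C$ on $\{0<d_C\le3\rho\}$. We construct a smooth field $Y'$ on $\{d_C<3\rho\}\setminus D$ that decreases

- $F$ everywhere,
- $d_C$ where $d_C\ge\rho$,
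- $d_D$ where $d_D\le\rho$.

It is enough to find a suitable vector at each point $p$.

Let $p\notin C$, and let $c$ be a nearest point of $C$. If $c'$ realizes $F(p)$, then

$$F(p)-F(c)\ge3|pc'|-|cc'|\ge|pc|.$$

So $F^\circ(p;\uparrow_p^c)\le-1+o(1)$ by Proposition 5.1(c). By Lemma 3.4(a), for $y\in C\cap B(p,\ell)$,

$$\langle\uparrow_p^c,\uparrow_p^y\rangle\ge|pc|/|py|-o(1).\tag{6.3}$$

In particular $d_C^\circ(p;\uparrow_p^c)\le-1+o(1)$. In the same way, if $0<d_D(p)\le\rho$ and $q$ is a nearest point of $D$, then $d_D^\circ(p;\uparrow_p^q)\le-1+o(1)$.

For $p\notin C$, take $\uparrow_p^c$ if $d_D(p)>\rho$. Otherwise take $\uparrow_p^c+\frac1{10}\uparrow_p^q$. This works because (6.3) gives $d_D^\circ(p;\uparrow_p^c)\le o(1)$.

For $p\in W$, let $\xi$ be the shortest vector of $\partial F(p)$ and put $e=-\xi/|\xi|$. Then $F^\circ(p;e)=-\sigma(p)$, and (6.1) gives $d_D^\circ(p;e)\le2\delta$. Take $e$ if $d_D(p)>\rho$. Otherwise take $e+\uparrow_p^q$, which decreases $d_D$ and, by (6.1), also $F$.

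Now interpolate between $Y'$ and $Y$ on $\{\rho\le d_C\le2\rho\}$, where both decrease $d_C$. A forward trajectory of the resulting field that stayed in a compact subset of $N\setminus D$ would enter $\{d_C<\rho\}$ and remain there. Then $F$ would decrease along it forever at a definite rate, which is impossible. □

*Proof of Theorem 3.3.* It suffices to prove the conclusion along a subsequence of any given subsequence. Start with $s=n$. Whenever $\Gamma\ne\emptyset$ along the subsequence, replace $C$ by $D$ and $s$ by $s-1$, using Lemmas 6.2–6.4. A set of rank zero is a point and has empty boundary. So we may assume $\Gamma=\emptyset$.

Choose $\rho=o(\ell)$ so small that $\{d_C\le4\rho\}\subset\operatorname{int}N$ and $Y$ decreases $d_C$ on $\{0<d_C\le4\rho\}$. Rescale by $1/\rho$. Taking $\rho$ smaller if necessary, for any choice of $x\in C$ the pointed manifolds $(M,x)$ converge smoothly to $\mathbb R^n$. By the rank condition and Lemma 3.5(a), the sets $C$ converge locally in the Hausdorff sense to $\mathbb R^s$, in suitable normal coordinates.

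We smooth $C$ by the ridge construction used in [FMN16]. Let

$$h(p)=\int_{T_pM}\tfrac12d_C^2(\exp_pw)\,\chi(w)\,dw,$$

where $\chi$ is a fixed smooth radial kernel of integral one, supported in the unit ball. In each of the limits above, $h$ converges smoothly to $\frac12d_{\mathbb R^s}^2$ plus a constant. On $\{d_C<4\}$, the eigenspaces of $\operatorname{Hess}h$ with eigenvalues greater than $\frac12$ therefore form a smooth bundle $E$ of rank $n-s$.

Let $S$ be the zero set of the $E$-component of $\nabla h$. By the implicit function theorem, $S$ is a closed smooth $s$-manifold, lies within $o(1)$ of $C$, and converges smoothly to $\mathbb R^s$ in each limit. Thus $T=\{d_S\le1\}$ is a tubular neighborhood of $S$ containing $C$ in its interior. Moreover $-\nabla d_S$ decreases $d_C$ on $\{\frac12\le d_C\le3\}$.

Interpolate between $-\nabla d_S$ and $Y$ on $\{2\le d_C\le3\}$. The resulting field on $N\setminus\operatorname{int}T$ is transverse to the boundary, and every forward trajectory reaches $\partial T$. The time needed is bounded by compactness, so every backward trajectory reaches $\partial N$. Hence $N\setminus\operatorname{int}T$ is a collar, and $N$ is diffeomorphic to $T$. □

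## 7 Local topology of collapsed manifolds

*Proof of Theorem 1.2.* We may assume $k=-1$. If $X$ is a point, take $S_m=M_m$. Otherwise write $p=x_m$.

Choose $r_0$ as in Theorem 1.1, and so small that every $x\in X$ with $0<|x_0x|\le2r_0$ admits a point $q$ with hyperbolic comparison angle $x_0xq$ greater than $3\pi/4$. If $\rho=\rho_m\to0$ sufficiently slowly, then $d_p$ has no critical points in $\{\rho\le d_p\le2r_0\}$, and

$$(\rho^{-1}M,p)\to(T_{x_0}X,o).$$

Put $C=\bar B(p,\rho)$. By critical point theory [GS77], there is a smooth field decreasing $d_p$ on $B(p,2r_0)\setminus C$. Smoothing the sphere of radius $r$ transversally to this field gives a compact smooth domain $N$. The flow shows that $N$ is homeomorphic to $\bar B(p,r)$ and that $\operatorname{int}N$ is diffeomorphic to $B(p,r)$. Since $d_C=d_p-\rho$ outside $C$, the domain $N$ is a regular neighborhood of $C$.

We check that $C$ is almost convex. Only points $x$ with $|px|=\rho$ need to be considered. Let $y\in C\setminus\{x\}$ and $v=\uparrow_x^y$. After rescaling, $x$ converges to a unit vector $\bar x$ of the tangent cone. Choose $q$ converging to $2\bar x$. Then $\uparrow^p\approx-\uparrow^q$ at every point within $o(\rho)$ of $x$. We claim that

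$$\tilde\angle qxy\ge\pi/2-o(1).$$

If $y$ converges to $\bar y\ne\bar x$, this follows from the cone identity

$$d(2\bar x,\bar y)^2-d(\bar x,\bar y)^2-1=2-2\langle\bar x,\bar y\rangle\ge0.$$

If $|xy|=o(\rho)$, then $d_p+d_q$ has derivative $o(1)$ along a minimal geodesic $xy$. Since $d_p(y)\le d_p(x)$, we get $d_q(y)\ge d_q(x)-o(|xy|)$, and the claim follows from (2.2).

By Toponogov's theorem, $\langle v,\uparrow_x^q\rangle\le o(1)$, so $\langle v,\uparrow_x^p\rangle\ge-o(1)$. An $o(1)$-perturbation of $v$ therefore makes an acute angle with $\uparrow_x^p$, and so belongs to $\Sigma_xC$.

Theorem 3.3 now gives (1) and (2). The manifold $S_m$ is connected because the ball is. It has nonzero $\mathbb Z_2$-homology in its top dimension, so (3) follows from Theorem 1.1. □

*Proof of Corollary 1.4.* Suppose $(M_m,p_m,R_m)$ are counterexamples with $c=1/m$. A subsequence of $(R_m^{-1}M_m,p_m)$ converges. Theorem 1.2 with $r=\min\{r_0,1\}$ gives a contradiction. □

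*Proof of Corollary 1.5.* Let $p$ and $q$ converge to the endpoints of the interval. The proof of Theorem 1.2 gives disjoint smoothed balls about $p$ and $q$ that are diffeomorphic to disk bundles. On the region between them $\uparrow^p\approx-\uparrow^q$. A smooth field close to $\uparrow^p$ therefore identifies this region with a product. □

*Proof of Theorem 1.6.* Suppose not. After scaling, there are counterexamples $N_m$ with $\sec\ge-\frac12$ and diameter tending to zero. An arbitrarily $C^2$-small conformal change makes the boundary strictly convex while keeping $\sec\ge-1$.

Extend $N_m$ to a complete manifold $M_m$ by attaching $\partial N_m\times[0,\infty)$ with a metric $dt^2+g_t$, where $g_t$ is nondecreasing in $t$. Strict convexity allows this to be done smoothly. Every minimal geodesic of $M_m$ with endpoints in $N_m$ stays in $N_m$. So $C=N_m$ satisfies the assumptions of Section 2 and is almost convex.

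The field $-\partial_t$ makes $N_m\cup(\partial N_m\times[0,1])$ a regular neighborhood of $C$. This neighborhood is diffeomorphic to $N_m$, and Theorem 3.3 gives a contradiction. □

## 8 Concluding remarks

Theorem 1.2 shows that the metric sphere $S(x_m,r)$ is homeomorphic to a linear sphere bundle over $S_m$, with fibers of dimension at least $\dim X-1$. This explains the gap in its cohomology found in [Kap05, Corollary 6.8].

Almost convexity is a first-order condition, and the construction gives no uniform bound on the second fundamental form of $S_m$. We do not prove that $S_m$ carries a metric of almost nonnegative sectional curvature. It would be interesting to know whether it does.
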